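\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\rr}{\mathbb R}
\newcommand{\cc}{\mathbb C}
\newcommand{\zz}{\mathbb Z}
\newcommand{\mco}{\mathcal O}
\newcommand{\var}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}

\title{On billiards that are analytically integrable at one point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Birkhoff Conjecture says that a convex planar billiard whose boundary has a whole collar foliated by caustics is an ellipse. A foliation by caustics near just one boundary point is no restriction in the smooth category: by a theorem of R.~Melrose, it always exists. We show that in the analytic category one point is enough: {\it a simple closed analytic planar curve, convex or not, whose billiard has a non-constant analytic first integral near one tangent line is an ellipse.} Thus for every other such curve the Melrose normal form diverges everywhere. To this end we prove two results on curves in an arbitrary analytic Riemannian surface: {\it 1) an analytic first integral given near one tangent geodesic continues along the whole curve; 2) a curve with such an integral has no point of zero geodesic curvature.} They reduce the statement to the collar version of the Birkhoff Conjecture, which was proved in recent preprints by OpenAI. The first result follows from a general continuation theorem for first integrals of holomorphic surface maps with a curve of parabolic fixed points.
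\end{abstract}

\tableofcontents

\section{Introduction and main results}

Let $\gamma$ be a planar curve, regarded as a mirror. Another curve is a {\it caustic} for $\gamma$ if its tangent lines remain tangent to it after reflection in $\gamma$. When $\gamma$ is a conic, the confocal conics are caustics, and they form an analytic foliation near $\gamma$. The Birkhoff Conjecture, which first appeared in print in \cite{por}, asserts that ellipses are the only strictly convex closed curves having an inner collar foliated by closed caustics.

M.~Bialy \cite{bialy} showed that only for circles is the entire phase cylinder foliated by non-contractible invariant curves. Versions of the conjecture for tables close to ellipses were proved in \cite{adk,ks}, and a version for centrally symmetric tables in \cite{bm22}. In September 2026 a proof of the collar version for all smooth tables of positive curvature appeared in the preprints \cite{oa1,oa2}, see Theorem \ref{toa} below. All these results assume closed invariant curves, hence information along the whole boundary. Information on a small arc is known to suffice when the first integral is polynomial in the velocity \cite{bm17,gl21}. In that case the mirror is algebraic.

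For smooth integrals, information on a small arc gives nothing. R.~Melrose \cite{mel} proved that near a tangent line to a smooth curve of non-zero curvature the billiard map is $C^\infty$-conjugate to
\begin{equation}(\theta,h)\mapsto(\theta+h,h).\label{melnf}\end{equation}
In particular, a germ of smooth foliation by caustics always exists. A.~Glutsyuk \cite{gl24} constructed such foliations along whole non-closed arcs. On the other hand, T.~Oshima \cite{osh} showed by an example that Melrose's equivalence theorem for glancing hypersurfaces fails in the analytic category. This leaves the following question, which is the Birkhoff Conjecture for germs:
\begin{quote}\it
For which analytic curves, and at which of their points, does there exist a germ of analytic foliation by caustics?
\end{quote}
The expected answer is: for conics only.

Here we answer this question for all simple closed analytic planar curves (Subsection 1.1 and Section 5). The main step is to show that on any analytic Riemannian surface, integrability at one point forces both strict convexity and integrability along the whole curve (Subsection 1.2, Sections 4 and 5). This in turn rests on a continuation theorem for first integrals of holomorphic maps (Subsection 1.3 and Section 3). Section 2 collects background material on formal logarithms, Lazutkin coordinates and the invariant area form.

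\subsection{Closed planar curves integrable at one point}

Let $\Sigma$ be an oriented surface with a real-analytic Riemannian metric. Let $\gamma$ be a connected immersed real-analytic curve in $\Sigma$, with length parameter $x$ and geodesic curvature $\kappa(x)$. For $x'$ close to $x$ the vector
$$\frac1{x'-x}\exp^{-1}_{\gamma(x)}\gamma(x')\in T_{\gamma(x)}\Sigma$$
depends analytically on $(x,x')$ and equals $\dot\gamma(x)$ for $x'=x$. Let $\alpha(x,x')$ be the small oriented angle from $\dot\gamma(x)$ to this vector. Three close parameter values $x_-,x,x_+$ are consecutive reflection points of a billiard trajectory when
\begin{equation}\alpha(x,x_-)+\alpha(x,x_+)=0.\label{law}\end{equation}
If $\kappa(x_0)\neq0$, then (\ref{law}) defines the germ at $(x_0,x_0)$ of the analytic {\it billiard map}
$$T:(x_-,x)\mapsto(x,x_+).$$
It fixes every point of the diagonal.

\begin{definition}\label{dint}
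Let $O=\gamma(x_0)$ and $\kappa(x_0)\neq0$. The curve $\gamma$ is {\it analytically integrable at} $O$ if there is a non-constant germ $F$ of analytic function at $(x_0,x_0)$ such that $F\circ T=F$.
\end{definition}

\begin{example}\label{exint}
Let $\gamma\subset\rr^2$ be not a line, and let $O\in\gamma$. In each of the following cases $\gamma$ is analytically integrable at $O$ or at points arbitrarily close to $O$.

(i) Near the tangent line at $O$ there is a non-constant analytic or meromorphic function on the space of oriented lines that is invariant under reflection at the points of $\gamma$ close to $O$. Indeed, evaluate it on the line through $\gamma(x)$ and $\gamma(x')$, and move $O$ off the zeros of $\kappa$ and the indeterminacy points, which are isolated. Then the resulting function or its reciprocal is analytic. This covers first integrals that are analytic in position and velocity near one tangent vector to $\gamma$, on whichever side of $\gamma$ the particle moves.

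(ii) A neighborhood of $O$ carries a non-singular analytic foliation such that $\gamma$ is a leaf and infinitely many leaves, accumulating to $\gamma$ from the convex side, are caustics. Indeed, we may assume $\kappa(O)\ne0$. Write the leaves as graphs $v=f(u,c)$. The map sending $(u,c)$ to the slope and intercept $(f_u,f-uf_u)$ of the tangent line has Jacobian $f_{uu}f_c\neq0$. Hence $c$ is an analytic function of the line, and it defines a function $F(x,x')$. The difference $F\circ T-F$ vanishes on a sequence of curves accumulating to the diagonal. Therefore it vanishes identically.
\end{example}

\begin{theorem}\label{tmain}
A simple closed real-analytic curve in the Euclidean plane that is analytically integrable at one point is an ellipse.
\end{theorem}

\begin{corollary}\label{cmain}
Let $\gamma\subset\rr^2$ be a simple closed real-analytic curve other than an ellipse. Then at no point is $\gamma$ a leaf of a germ of non-singular analytic foliation by caustics. At each point of non-zero curvature every non-constant formal first integral of $T$ diverges, and $T$ is not analytically conjugate to {\rm(\ref{melnf})}.
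\end{corollary}

In particular, the Taylor series of the interpolating Hamiltonian of Marvizi and Melrose \cite{mm} diverges at every boundary point of every non-elliptic analytic table of positive curvature.

\begin{remark}
Neither analyticity assumption in Theorem \ref{tmain} can be replaced by $C^\infty$-smoothness. For the integral this follows from Melrose's theorem. For the curve it is seen by deforming an ellipse away from $O$.
\end{remark}

The last step in the proof of Theorem \ref{tmain} is the following result.

\begin{theorem}[OpenAI {\cite[Theorem 1.1]{oa1}}, based on \cite{oa2}]\label{toa}
Let $\Omega\subset\rr^2$ be a bounded convex domain with $C^\infty$-smooth boundary of positive curvature and length $\ell$. Consider its billiard map on the cylinder $(\rr/\ell\zz)\times(0,\pi)$, with coordinates the length parameter and the angle of the outgoing ray with the boundary. Suppose that an invariant open annulus $\mathcal U$ contains $(\rr/\ell\zz)\times(0,\eta)$ for some $\eta>0$. Suppose also that there is a homeomorphism $S^1\times(0,1)\to\mathcal U$ sending each circle $S^1\times\{c\}$ to a non-contractible invariant curve. Then $\partial\Omega$ is an ellipse.
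\end{theorem}

\begin{remark}
Theorem \ref{toa} is quoted from preprints. It is used only in Theorem \ref{tmain} and Corollary \ref{cmain}, and there only for curves of nowhere vanishing curvature. The results of the next two subsections do not depend on it. We do not prove that an arbitrary {\it non-closed} analytically integrable germ is a conic. Theorem \ref{tcomplex} gives a necessary condition for such germs.
\end{remark}

\subsection{Curves on Riemannian surfaces. Absence of inflection points}

\begin{theorem}\label{triem}
Let $\gamma$ be a connected immersed real-analytic curve in an oriented real-analytic Riemannian surface. Let $\gamma$ be analytically integrable at one point. Then the following statements hold.

1) The geodesic curvature of $\gamma$ vanishes nowhere.

2) The billiard map has a single-valued analytic first integral $W$ on a neighborhood of the whole diagonal in $\gamma\times\gamma$, and
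\begin{equation}W(x,x')=\frac{\kappa^2(x)}{12}(x'-x)^3+O((x'-x)^4).\label{was}\end{equation}

3) If $\gamma$ is closed, then a neighborhood of the diagonal is analytically foliated by $T$-invariant closed curves, the diagonal being a leaf.
\end{theorem}

Statement 1) may be compared with J.~Mather's theorem \cite{mather} that a convex planar table with a point of zero curvature has no non-contractible invariant circles. In Theorem \ref{triem} the curve need be neither convex nor closed, and the integral is given only near one point, which may be far from the zero of the curvature.

In the Euclidean plane the same proof excludes complex inflection points. We equip $\cc^2$ with the complex-bilinear extension of the Euclidean product. A line is {\it isotropic} if its slope is $\pm i$.

\begin{theorem}\label{tcomplex}
Let a germ of real-analytic planar curve be analytically integrable at its base point. Let $\widehat\gamma:S\to\cc^2$ be a holomorphic map of a connected Riemann surface that extends this germ. Then $\widehat\gamma$ has no immersed inflection point with non-isotropic tangent line.
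\end{theorem}

For integrals polynomial in the velocity, the conclusion of Theorem \ref{tcomplex} is contained, in projectively dual form, in a theorem of M.~Bialy and A.~Mironov \cite{bm17}.

\begin{example}
The strictly convex graph of the function $f(u)=u^2+e^u$ is analytically integrable at none of its points. Indeed, at $u_0=\ln2+\pi i$ one has $f''(u_0)=0$ and $f'(u_0)=2u_0-2\neq\pm i$.
\end{example}

\subsection{Continuation of first integrals along a curve of fixed points}

\begin{definition}\label{dgraz}
Let $U\subset\cc$ be a domain. A {\it grazing map} over $U$ is a holomorphic map defined on a neighborhood of $U\times\{0\}$ in $\cc^2$ and having the form
\begin{equation}T(x,y)=\bigl(x+a(x)y+O(y^2),\ y+b(x)y^2+O(y^3)\bigr).\label{graz}\end{equation}
It is {\it regular} if $a$ vanishes nowhere on $U$. It is {\it conservative} if it preserves a holomorphic form $\omega=y^m\sigma(x,y)\,dx\wedge dy$, where $m\in\zz_{\geq0}$ and $\sigma(x,0)$ vanishes nowhere. A {\it first integral at} $x_0\in U$ is a non-constant holomorphic germ $F$ at $(x_0,0)$ with $F\circ T=F$.
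\end{definition}

\begin{theorem}\label{tcont}
Let $T$ be a regular grazing map over $U$. A first integral of $T$ at one point of $U$ continues analytically, as a first integral, along every path in $U\times\{0\}$ issuing from that point.
\end{theorem}

Transporting the integral along orbits does not by itself prove the theorem. An orbit moves in the $x$-plane almost along a straight line of direction $y$. So over a distant point $x_1$ we reach only those $y$ that are nearly parallel to $x_1-x_0$, and these do not fill a neighborhood of $y=0$. The point is that the set reached by the orbits contains the boundary circles of a family of {\it parabolic} discs, whose centers run from $(x_0,0)$ to $(x_1,0)$. The classical Hartogs argument then fills these discs.

\begin{remark}
Theorem \ref{tcont} uses no invariant area form and no reflection law. It applies equally to the outer billiard map near an analytic table of positive curvature. It also applies to the $q$-th iterate of an analytic area-preserving map near a regular curve of $q$-periodic points, provided that the differential of this iterate is nowhere the identity on the curve.
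\end{remark}

\section{Background material on grazing maps}

The facts in this section are standard. We include short proofs, since we need them in the holomorphic setting, and in Subsection 2.1 also at the zeros of $a$.

\subsection{Formal logarithm}

Let $T$ be a grazing map over $U$, not necessarily regular. The composition operator $T^*$ acts on the ring $\mco(U)[[y]]$ of formal series in $y$ with coefficients holomorphic on $U$. By (\ref{graz}), the operator $T^*-1$ raises the order in $y$ by at least one. Hence the series
$$X=\log T^*=\sum_{n\geq1}\frac{(-1)^{n-1}}n(T^*-1)^n$$
is well defined. Modulo each power of $y$, the operator $\exp(tX)$ is polynomial in $t$. It is a ring homomorphism for positive integers $t$, and therefore for all $t$. Thus $X$ is a derivation, that is, a formal vector field:
\begin{equation}X=\sum_{n\geq1}P_n(x)y^n\frac\partial{\partial x}+\sum_{n\geq2}Q_n(x)y^n\frac\partial{\partial y},\qquad P_n,Q_n\in\mco(U),\label{flog}\end{equation}
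with $P_1=a$ and $Q_2=b$. We call it the {\it formal logarithm} of $T$. It is $T$-invariant. If $T$ preserves a form $\omega$, then $L_X\omega=0$, by the same polynomiality argument. The construction commutes with changes of coordinates preserving $\{y=0\}$, and with restriction to a $T$-invariant line $\{x=\mathrm{const}\}$.

We say that $X$ {\it converges at} $x_0\in U$ if (\ref{flog}) is the expansion of a vector field holomorphic near $(x_0,0)$. Equivalently, there is a $C>0$ such that $|P_n|,|Q_n|\leq C^n$ for all $n$ on some fixed neighborhood of $x_0$. This property does not depend on the coordinates. Convergence of a series from $\mco(U)[[y]]$ at $x_0$ is understood in the same way.

\subsection{Lazutkin coordinates and formal first integrals}

The following coordinates were introduced for billiards by V.~Lazutkin \cite{laz}. For general area-preserving billiard-like maps see \cite[Subsection 7.3]{gl19}.

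\begin{proposition}\label{plaz}
Near each point of $U\times\{0\}$ a regular grazing map can be brought, by a holomorphic change of coordinates preserving $\{y=0\}$, to the form
\begin{equation}T(x,y)=(x+y+O(y^2),\ y+O(y^3)).\label{lazf}\end{equation}
\end{proposition}

\begin{proof}
Let $\nu(x)$ be a nowhere vanishing local solution of $a\nu'+b\nu=0$, and let $\xi'=\nu/a$. Set $\zeta=\nu(x)y$. Then
$$\zeta\circ T=\zeta+(a\nu'+b\nu)y^2+O(y^3)=\zeta+O(\zeta^3),\qquad \xi\circ T=\xi+\zeta+O(\zeta^2).$$
So $(\xi,\zeta)$ are the required coordinates.
\end{proof}

\begin{proposition}\label{pformal}
Let $T$ have the form {\rm(\ref{lazf})} over a disc $D$, and let $F=\sum F_n(x)y^n$ be a first integral at $x_0\in D$. Then all the coefficients $F_n$ extend holomorphically to $D$, and the resulting series $\widehat F\in\mco(D)[[y]]$ is $T$-invariant. The function $F_0$ is constant, and so is the first non-zero coefficient of $F-F_0$.
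\end{proposition}

\begin{proof}
By (\ref{lazf}), one has $(T^*-1)(F_ny^n)=F_n'y^{n+1}+O(y^{n+2})$. The coefficient of $y^{n+1}$ in $F\circ T-F$ vanishes. This expresses $F_n'$ as a linear combination of $F_0,\dots,F_{n-1}$ and their derivatives, with coefficients holomorphic on $D$. Induction gives the extension, and invariance follows from the identity theorem. The same relations, applied to $F$ and then to $F-F_0$, give the last statement.
\end{proof}

\begin{proposition}\label{pconv}
If a regular conservative grazing map has a first integral at $x_0$, then its formal logarithm converges at $x_0$.
\end{proposition}

\begin{proof}
We use the coordinates (\ref{lazf}). By Proposition \ref{pformal}, one has $F-F_0=cy^n(1+O(y))$ with $n\geq1$ and a constant $c\neq0$. Set
$$h=\left(\frac{F-F_0}c\right)^{1/n}=y+O(y^2).$$
The holomorphic functions $h\circ T$ and $h$ have the same $n$-th power and the same linear term in $y$. Hence they coincide. In the coordinates $(x,h)$ write $\omega=h^m\widetilde\sigma(x,h)\,dx\wedge dh$, and set $\theta=\int_{x_0}^x\widetilde\sigma(s,h)\,ds$. Then $(\theta,h)$ are local coordinates in which
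$$\omega=h^md\theta\wedge dh,\qquad T(\theta,h)=(\theta+\tau(\theta,h),h),\qquad\tau(\theta,0)=0.$$
Invariance of $\omega$ gives $\partial\tau/\partial\theta=0$. Therefore $X=\tau(h)\,\partial/\partial\theta$, which is holomorphic.
\end{proof}

\subsection{The billiard map as a grazing map}

\begin{proposition}\label{pbil}
Near an arc on which $\kappa\neq0$, the complexified billiard map, written in the coordinates $(x,y)$ with $y=x'-x$, is a regular conservative grazing map. One has $a\equiv1$, and the invariant form is
\begin{equation}\omega=\left(\tfrac14\kappa^2(x)y+O(y^2)\right)dx\wedge dy.\label{omega}\end{equation}
\end{proposition}

\begin{proof}
In normal coordinates centered at $\gamma(x)$ one finds
\begin{equation}\alpha(x,x')=\tfrac12\kappa(x)(x'-x)+O((x'-x)^2).\label{alas}\end{equation}
So (\ref{law}) can be solved for $x_+$, and $x_+-x=(x-x_-)+O((x-x_-)^2)$. This is (\ref{graz}) with $a\equiv1$.

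The invariant form is the usual one, see \cite[Chapter 3]{tab} and \cite[Subsection 7.1]{gl19}. Let $L(x,x')$ be the distance from $\gamma(x)$ to $\gamma(x')$, taken with the sign of $x'-x$. It is analytic, and the first variation formula gives
$$dL=\cos\alpha(x',x)\,dx'-\cos\alpha(x,x')\,dx.$$
By (\ref{law}), the right-hand side equals $T^*\vartheta-\vartheta$, where $\vartheta=\cos\alpha(x,x')\,dx$. Hence $\omega=d\vartheta=\sin\alpha\,dx\wedge d\alpha$ is invariant. Formula (\ref{omega}) follows from (\ref{alas}).
\end{proof}

\begin{remark}\label{rcomplex}
For a holomorphic curve in $\cc^2$, near an immersed point with non-isotropic tangent, we define $\alpha$ by
$$\tan\alpha(x,x')=\frac{\det(\dot\gamma(x),\gamma(x')-\gamma(x))}{\langle\dot\gamma(x),\gamma(x')-\gamma(x)\rangle},\qquad\alpha(x,x)=0.$$
This does not depend on the parametrization, and the complex length $x$ is a local coordinate. Proposition \ref{pbil} holds in this setting with the same proof.
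\end{remark}

\section{Continuation of first integrals. Proof of Theorem \ref{tcont}}

The theorem is deduced from the following lemma.

\begin{lemma}[Main Lemma]\label{lmain}
Let $T$ have the form {\rm(\ref{lazf})} over the disc $D=\{|x|<R\}$. Let $F$ be a first integral at $0$, and let $\widehat F\in\mco(D)[[y]]$ be its series from Proposition \ref{pformal}. Then $\widehat F$ converges at every point $p$ with $|p|<R/2$.
\end{lemma}

In Subsection 3.1 we extend $F$ along orbits. In Subsection 3.2 we fill the parabolic discs and prove the lemma. The theorem is proved in Subsection 3.3.

\subsection{Extension along orbits}

Fix $p$, and fix numbers $\rho,\rho_1$ with $2|p|<\rho<\rho_1<R$. The map $T$ is the identity on $\{y=0\}$ and has invertible differential there. Hence there are $\eta,K>0$ such that $T$ and $T^{-1}$ are holomorphic near $\{|x|\leq\rho_1,\ |y|\leq\eta\}$, and on this set the point $(\tilde x,\tilde y)=T^{\pm1}(x,y)$ satisfies
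\begin{equation}|\tilde x-x\mp y|\leq K|y|^2,\qquad|\tilde y-y|\leq K|y|^3.\label{step}\end{equation}

\begin{proposition}\label{porb}
There is a constant $K_1$ such that the following holds for all small $r>0$. Let
$$\frac r2<|y|<2r,\qquad n\in\zz,\qquad|x|<\rho,\qquad|x+ny|<\rho.$$
Then the iterate $(x_n,y_n)=T^n(x,y)$ is defined, and
$$|x_n-x-ny|\leq K_1r,\qquad|y_n|\leq3r.$$
\end{proposition}

\begin{proof}
One has $|n|\leq4\rho/r$. Let $n>0$; the case $n<0$ is the same with $T^{-1}$ in place of $T$. Suppose that $j\leq n$, and that $|x_i|\leq\rho_1$ and $|y_i|\leq3r$ for $0\le i<j$. Summing (\ref{step}), we get
$$|y_i-y|\leq27Kr^3i\leq108K\rho r^2\quad\text{for }i\leq j,$$
$$|x_j-x-jy|\leq j(108K\rho+9K)r^2\leq K_1r,\qquad K_1=4\rho(108K\rho+9K).$$
By convexity, $|x+jy|<\rho$. So $|x_j|\leq\rho_1$ and $|y_j|\leq3r\leq\eta$, provided that $r$ is small in terms of $K,\rho,\rho_1,\eta$. Induction on $j$ finishes the proof.
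\end{proof}

Choose $\var\in(0,\rho)$ so small that $F$ is holomorphic on the bidisc $B=\{|x|<2\var,\ |y|<2\var\}$ and on $T(B)$, with $F\circ T=F$ on $B$. Then fix an $r$ for which Proposition \ref{porb} holds, $K_1r<\var$ and $3r<\var$. Consider the open set
$$\mathcal V=\Bigl\{(x,y)\ :\ |x|<\rho,\quad\frac r2<|y|<2r,\quad|x+ny|<\var\text{ for some }n\in\zz\Bigr\}.$$
An integer $n$ with $|x+ny|<\var$ will be called {\it admissible} for $(x,y)$.

\begin{proposition}\label{pext}
The formula $\widetilde F(x,y)=F(T^n(x,y))$, with $n$ admissible, defines a single-valued holomorphic function on $\mathcal V$. It coincides with $F$ on $\mathcal V\cap\{|x|<\var\}$.
\end{proposition}

\begin{proof}
For admissible $n$ one has $T^n(x,y)\in B$, by Proposition \ref{porb}. The admissible integers for a given point form an interval in $\zz$, since a disc is convex. Two consecutive ones give the same value, since $F\circ T=F$ on $B$. So $\widetilde F$ is well defined. An integer admissible for a point is admissible for all nearby points, so $\widetilde F$ is holomorphic. If $|x|<\var$, then $n=0$ is admissible.
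\end{proof}

\subsection{Parabolic discs. Proof of the Main Lemma}

For $\lambda\in\cc$ set
\begin{equation}\xi_\lambda(y)=\lambda\Bigl(p+\overline p\,\frac{y^2}{r^2}\Bigr).\label{discs}\end{equation}
The holomorphic disc $\{(\xi_\lambda(y),y):|y|\leq r\}$ meets the curve of fixed points at $(\lambda p,0)$.

\medskip
\noindent{\bf Claim.} {\it For $\lambda\in[0,1]$ the boundary of this disc lies in $\mathcal V$.}

\begin{proof}
Let $y=re^{i\psi}$. Then
$$\xi_\lambda(y)=2\lambda\re(pe^{-i\psi})\,e^{i\psi}.$$
Thus $\xi_\lambda(y)$ is a {\it real} multiple of $y$, and $|\xi_\lambda(y)|\leq2|p|<\rho$. Hence $|\xi_\lambda(y)+ny|\leq r/2<\var$ for some integer $n$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lmain}]
By the claim and compactness, there are a connected neighborhood $N\subset\cc$ of the segment $[0,1]$ and a number $\delta\in(0,\var/2)$ such that
$$(\xi_\lambda(y)+\mu,y)\in\mathcal V,\quad\lambda p+\mu\in D\qquad\text{whenever }\lambda\in N,\ |\mu|<\delta,\ |y|=r.$$
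The Cauchy integral
$$J(\lambda,\mu,y)=\frac1{2\pi i}\oint_{|\zeta|=r}\frac{\widetilde F(\xi_\lambda(\zeta)+\mu,\zeta)}{\zeta-y}\,d\zeta$$
is therefore holomorphic for $\lambda\in N$, $|\mu|<\delta$, $|y|<r$.

If $\lambda$ is small, then $|\xi_\lambda(y)+\mu|<\var$ for all $|y|\leq r$. In this case Proposition \ref{pext} and the Cauchy formula give
$$J(\lambda,\mu,y)=F(\xi_\lambda(y)+\mu,y).$$
So for small $\lambda$ we have an equality of formal series in $y$:
\begin{equation}J(\lambda,\mu,y)=\widehat F\Bigl(\lambda p+\mu+\lambda\overline p\,\frac{y^2}{r^2},\ y\Bigr).\label{formeq}\end{equation}
Each coefficient on the right is a finite sum of derivatives of the functions $F_j$ at the point $\lambda p+\mu\in D$, multiplied by monomials in $\lambda$. Thus the coefficients on both sides are holomorphic on the connected set $N\times\{|\mu|<\delta\}$, and (\ref{formeq}) holds on the whole of it.

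Take $\lambda=1$ and substitute $\mu=x-p-\overline p\,y^2/r^2$. We get
$$\widehat F(x,y)=J\Bigl(1,\ x-p-\overline p\,\frac{y^2}{r^2},\ y\Bigr)$$
as formal series in $y$, for $x$ close to $p$. The right-hand side is holomorphic near $(p,0)$. Hence $\widehat F$ converges at $p$.
\end{proof}

\subsection{Proof of Theorem \ref{tcont}}

By Proposition \ref{plaz}, every point of $U$ is the center of a coordinate disc $\{|x|<5R\}$ over which $T$ has the form (\ref{lazf}). Let $D'=\{|x|<R\}$, and let $F$ be a first integral at some $x_0\in D'$. The disc of radius $4R$ centered at $x_0$ lies in the chart, and the concentric disc of radius $2R$ contains $D'$. By the Main Lemma, $\widehat F$ converges at every point of $D'$. Its sum is a holomorphic $T$-invariant function near $D'\times\{0\}$ that extends $F$. Any path in $U$ splits into finitely many arcs, each lying in one of the discs $D'$. Continuing $F$ along them one after another proves the theorem.\qed

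\medskip
Together with Proposition \ref{pconv}, this gives the following statement.

\begin{corollary}\label{cconv}
If a regular conservative grazing map over $U$ has a first integral at one point, then its formal logarithm converges at every point of $U$.
\end{corollary}

\section{Inflection points. Proof of Theorem \ref{tcomplex}}

In this section $\gamma$ is a germ at $x=0$ either of a real-analytic curve in an analytic Riemannian surface, or of an immersed holomorphic curve in $\cc^2$ with non-isotropic tangent. We assume that $\kappa(0)=0$ and $\kappa\not\equiv0$. Thus $\gamma$ has contact of some finite order $k\geq3$ with its tangent geodesic.

\begin{lemma}\label{lflat}
The complexified billiard map has no first integral at any complex point $x\neq0$ close enough to $0$.
\end{lemma}

In Subsection 4.1 we blow up the inflection point and obtain a map of one variable that depends only on $k$. Quasihomogeneous models of this kind are used for polynomial integrals in \cite{gl21}. In Subsection 4.2 we show that the formal logarithm of this map diverges. In Subsection 4.3 we pass from the punctured disc to its center by the maximum principle.

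\subsection{Blow-up and the model map}

Set
$$\varphi(r)=1+r+\dots+r^{k-1}.$$

\begin{proposition}\label{pflat}
There is a constant $c\neq0$ such that
\begin{equation}\alpha(x,x')=c\left(\frac{x'^k-x^k}{x'-x}-kx^{k-1}\right)+O(\varrho^k),\qquad\varrho=|x|+|x'|.\label{alflat}\end{equation}
\end{proposition}

\begin{proof}
In $\cc^2$ choose orthonormal coordinates $(u,v)$ in which $\gamma$ is a graph $v=f(u)=cu^k+O(u^{k+1})$. Then $x=u+O(u^2)$ and
$$\alpha=\arctan\frac{f(u')-f(u)}{u'-u}-\arctan f'(u).$$
This implies (\ref{alflat}).

On a Riemannian surface it is enough to prove (\ref{alflat}) for real $x,x'$, since $\alpha$ is analytic. Let $(u,v)$ be Fermi coordinates along the tangent geodesic. The metric is $E^2du^2+dv^2$ with $E=1+O(v^2)$, and $\gamma$ is again a graph as above. The geodesics that are $C^1$-close to the $u$-axis are graphs $v(u)$. They satisfy an analytic second order equation of which $v\equiv0$ is a solution. Hence
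$$v''=O(|v|+|v'|).$$
Consider the geodesic segment from $\gamma(x)$ to $\gamma(x')$, and let $M$ be the maximum of $|v|+|v'|$ on it. At its ends $v=O(\varrho^k)$. At some intermediate point $v'$ equals the difference quotient of $f$, which is $O(\varrho^{k-1})$. Thus $M\leq O(\varrho^{k-1})+O(\varrho)M$, and so $M=O(\varrho^{k-1})$. Therefore $v'$ differs from this difference quotient by $O(\varrho^k)$ on the whole segment. Finally, at a point of $\gamma$ a direction of slope $s=O(\varrho^{k-1})$ makes the angle $\arctan(s/E)=s+O(\varrho^k)$ with $\partial/\partial u$. This gives (\ref{alflat}).
\end{proof}

\begin{proposition}\label{pblow}
In the coordinates $(x,z)$, where $z=r-1$ and $r=x'/x$, the billiard map extends to a grazing map over a full disc centered at $x=0$. The line $\{x=0\}$ is invariant. The restriction to it is the germ $r\mapsto g(r)$ defined by
\begin{equation}\varphi(g(r))+\varphi(1/r)=2k,\qquad g(1)=1.\label{model}\end{equation}
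One has
\begin{equation}g(1+z)=1+z-\beta z^2+O(z^3),\qquad\beta=\frac{2k-1}3.\label{beta}\end{equation}
\end{proposition}

\begin{proof}
By (\ref{alflat}), the function
$$\Phi(x,r)=\frac{\alpha(x,xr)}{cx^{k-1}}$$
is holomorphic near $(0,1)$. It satisfies $\Phi(x,1)=0$ and $\Phi(0,r)=\varphi(r)-k$. For $x_\pm=xr_\pm$, the reflection law (\ref{law}) reads $\Phi(x,r_+)+\Phi(x,r_-)=0$. Since $\varphi'(1)\neq0$, it has a holomorphic solution $r_+=\iota(x,r_-)$, and $\iota(x,1+z)=1-z+O(z^2)$. The billiard map becomes
$$(x,r)\mapsto(xr,\ \iota(xr,1/r)),\qquad\text{that is,}\qquad(x,z)\mapsto(x+xz,\ z+O(z^2)).$$
This is a grazing map with $a(x)=x$. Setting $x=0$ gives (\ref{model}). Substituting $\varphi(1+z)=k+\binom k2z+\binom k3z^2+\dots$ into (\ref{model}), we get $\beta=1+2\binom k3/\binom k2$. This is (\ref{beta}).
\end{proof}

\subsection{The model map does not embed in a flow}

\begin{proposition}\label{pmodel}
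For $k\geq3$ the formal logarithm of the germ $g$ diverges.
\end{proposition}

We follow the classical scheme for proving that entire and rational maps have no analytic fractional iterates \cite{baker,szek}: the time form of the flow is spread by the dynamics until it becomes global. In our case $g$ is a branch of an algebraic correspondence, which may be multivalued. The next proposition shows that this branch is single-valued on the half of the sphere where we need it. We use the coordinate
$$w=\frac1z+\frac12=\frac{r+1}{2(r-1)}.$$
It sends $r=1$ to infinity, and the rest of the set $\{|r|\geq1\}\cup\{\infty\}$ onto the closed half-plane $\Pi=\{\re w\geq0\}$. The involution $r\mapsto1/r$ becomes $w\mapsto-w$. Let $G$ denote the germ $g$ written in this coordinate. Equation (\ref{model}) is symmetric in $g(r)$ and $1/r$. Together with (\ref{beta}), this gives
\begin{equation}G(w)=w+\beta+O(1/w),\qquad G^{-1}(w)=-G(-w)\qquad\text{near }w=\infty.\label{gw}\end{equation}

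\begin{proposition}\label{phalf}
The germ $G$ extends holomorphically to a neighborhood of $\Pi$. There is a $\delta>0$ such that $\re G(w)\geq\re w+\delta$ on $\Pi$.
\end{proposition}

\begin{proof}
By the triangle inequality,
\begin{equation}|\varphi(r)|<k\qquad\text{for }|r|\leq1,\ r\neq1.\label{tri}\end{equation}
The roots of $\varphi$ are the $k$-th roots of unity other than $1$. By the Gauss--Lucas Theorem, its critical points lie in their convex hull. So by (\ref{tri}) all the critical values have modulus less than $k$.

Consider the closed disc $\Delta=\{|s-2k|\leq k\}$. On it $|s|\geq k$, with equality only at $s=k$. Hence $\Delta$ contains no critical value, and $\varphi^{-1}$ has a holomorphic branch near $\Delta$ with $\varphi^{-1}(k)=1$. For $|r|\geq1$, including $r=\infty$, the point $2k-\varphi(1/r)$ lies in $\Delta$. So the formula
$$g(r)=\varphi^{-1}(2k-\varphi(1/r))$$
extends $g$ holomorphically to a neighborhood of $\{|r|\geq1\}\cup\{\infty\}$. If $r$ belongs to this set and $r\neq1$, then $|\varphi(g(r))|>k$, and hence $|g(r)|>1$, both by (\ref{tri}).

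Thus $G$ is holomorphic near $\Pi$, and $\re G>0$ on $\Pi$. The harmonic function $\re(G(w)-w)$ is positive on the imaginary axis and tends to $\beta>0$ at infinity. By the minimum principle it has a positive lower bound on $\Pi$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pmodel}]
Suppose that the formal logarithm $V(z)\,\partial/\partial z$ of $g$ converges. Here $V(z)=-\beta z^2+O(z^3)$. The form $\chi=dz/V(z)$ is $g$-invariant. In the coordinate $w$ it is holomorphic on a domain $\{|w|>M\}$, and
$$\chi=\left(\frac1\beta+O(1/w)\right)dw.$$
Fix an integer $n$ with $n\delta>M$. By Proposition \ref{phalf}, the iterate $G^n$ maps $\Pi$ into $\{\re w>M\}$. So the form $\chi_+=(G^n)^*\chi$ is holomorphic near $\Pi$. It coincides with $\chi$ for large $|w|$, by invariance.

By (\ref{gw}), the germ $G^{-1}$ extends in the same way to $-\Pi$, and its $n$-th iterate maps $-\Pi$ into $\{\re w<-M\}$. So $\chi_-=(G^{-n})^*\chi$ is holomorphic near $-\Pi$, and it too coincides with $\chi$ for large $|w|$.

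Both forms $\chi_\pm$ are holomorphic near the imaginary axis, and they agree on its ends. Hence they agree near the whole axis. Together they define a form $e(w)\,dw$, where $e$ is entire and tends to $1/\beta$ at infinity. By Liouville's Theorem, $\chi=dw/\beta$. Its invariance gives $G(w)=w+\beta$, that is,
$$g(r)=1+\frac{r-1}{1+\beta(r-1)}.$$
Now (\ref{model}) is an identity between rational functions. The term $\varphi(1/r)$ has a pole at $r=0$. So $g$ must have a pole there, which means that $\beta=1$. By (\ref{beta}), this gives $k=2$, a contradiction.
\end{proof}

\subsection{Proofs of Lemma \ref{lflat} and Theorem \ref{tcomplex}}

\begin{proof}[Proof of Lemma \ref{lflat}]
Choose $\var>0$ such that Proposition \ref{pblow} holds over the disc $\{|x|<2\var\}$ and $\kappa\neq0$ on the punctured disc $U=\{0<|x|<2\var\}$. Over $U$ the billiard map is a regular conservative grazing map: the identities from the proof of Proposition \ref{pbil} hold there by analyticity. Suppose that it has a first integral at some point of $U$. By Corollary \ref{cconv}, its formal logarithm $X$ converges at every point of $U$.

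Over $U$ the substitution $y=xz$ is a change of coordinates preserving the curve of fixed points. So the expansion
$$X=\sum P_n(x)z^n\frac\partial{\partial x}+\sum Q_n(x)z^n\frac\partial{\partial z}$$
also converges at every point of $U$. By compactness, there is a $C$ such that $|Q_n(x)|\leq C^n$ for all $n$ on the circle $|x|=\var$. By Proposition \ref{pblow} and Subsection 2.1, the functions $Q_n$ are holomorphic on the full disc. The maximum principle gives $|Q_n(0)|\leq C^n$. But $\sum Q_n(0)z^n\,\partial/\partial z$ is the formal logarithm of $g$. This contradicts Proposition \ref{pmodel}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tcomplex}]
Let $S^o\subset S$ be the set of points at which $\widehat\gamma$ is immersed, has non-isotropic tangent and has non-zero curvature. It contains the base point of the given germ. So its complement is discrete, and $S^o$ is connected. By Remark \ref{rcomplex}, the billiard map is a regular grazing map over every small coordinate disc in $S^o$. By Theorem \ref{tcont}, it has a first integral at every point of $S^o$. An immersed inflection point with non-isotropic tangent would have a punctured neighborhood contained in $S^o$. This is impossible by Lemma \ref{lflat}.
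\end{proof}

\section{From one point to a collar. Proofs of Theorems \ref{triem}, \ref{tmain} and Corollary \ref{cmain}}

\begin{proof}[Proof of Theorem \ref{triem}]
Let $\gamma$ be analytically integrable at $O$. Let $I$ be the connected component of the set $\{\kappa\neq0\}$ containing $O$. By Proposition \ref{pbil} and Theorem \ref{tcont}, the complexified billiard map has a first integral at every point of $I$. A boundary point of $I$ in $\gamma$ would be an isolated zero of the analytic function $\kappa$, and this is excluded by Lemma \ref{lflat}. Hence $I=\gamma$. This proves statement 1).

By Proposition \ref{pconv}, the formal logarithm $X$ converges at every point of $\gamma$. Its coefficients are determined locally by $T$. So they are real-valued and single-valued on $\gamma$, even if $\gamma$ is closed and the continuation of the given integral has monodromy. Therefore the local sums of $X$ fit together into one real-analytic vector field on a tubular neighborhood of the diagonal.

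Since $L_X\omega=0$, the 1-form $i_X\omega$ is closed. By (\ref{flog}) and Proposition \ref{pbil},
$$i_X\omega=\left(\tfrac14\kappa^2(x)y^2+O(y^3)\right)dy+O(y^3)\,dx,\qquad y=x'-x.$$
This form vanishes on the diagonal, onto which the neighborhood retracts. So it has a single-valued analytic primitive $W$ vanishing on the diagonal, and $W$ satisfies (\ref{was}). Both $X$ and $\omega$ are $T$-invariant. Hence $W\circ T-W$ is constant. It is zero, since $T$ fixes the diagonal. This proves statement 2).

By (\ref{was}) and statement 1), the real cube root
$$H=W^{1/3}=\left(\frac{\kappa^2(x)}{12}\right)^{1/3}y+O(y^2)$$
is an analytic first integral, and $(x,H)$ are coordinates near the diagonal. If $\gamma$ is closed, then for small $c_0>0$ they identify a neighborhood of the diagonal with $\gamma\times(-c_0,c_0)$. Each circle $\{H=c\}$ in this neighborhood is invariant under $T$ and $T^{-1}$. This proves statement 3).
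\end{proof}

\begin{proof}[Proof of Theorem \ref{tmain}]
By statement 1) of Theorem \ref{triem}, the curvature of $\gamma$ vanishes nowhere. Being simple and closed, $\gamma$ bounds a strictly convex domain. Orient it so that $\kappa>0$. By (\ref{alas}), $(x,\alpha)$ are coordinates near the diagonal. For $\alpha>0$ they are the coordinates of Theorem \ref{toa}, and $T$ is the billiard map of the domain.

Let $H$ be the integral constructed above. For small $c_0$ the annulus $\mathcal U=\{0<H<c_0\}$ is invariant. By compactness it contains $\{0<\alpha<\eta\}$ for some $\eta>0$. It is the product of the non-contractible invariant circles $\{H=c\}$, $0<c<c_0$. By Theorem \ref{toa}, $\gamma$ is an ellipse.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cmain}]
A germ of analytic foliation by caustics makes $\gamma$ analytically integrable at some point, by Example \ref{exint}. So does a convergent non-constant formal first integral. So does an analytic conjugacy to (\ref{melnf}), since the coordinate $h$ is then a first integral. In each case $\gamma$ would be an ellipse, by Theorem \ref{tmain}.
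\end{proof}

\end{document}
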